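\documentclass[a4paper,reqno]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\He}{{\mathbb H}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\Sc}{{\mathcal S}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\step}[1]{\par\medskip\noindent{\it #1\/}}

\title{Nilpotent groups in Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated group of polynomial growth which is not virtually abelian admits a bi-Lipschitz embedding into a Banach lattice if and only if the lattice has no finite cotype. This extends the theorem of Cheeger and Kleiner from $L^1$ to the largest possible class of lattices. For the discrete Heisenberg groups we find the optimal exponent in the lower bound for the distortion of balls in lattices with a lower $q$-estimate. We also show that every Carnot group embeds into a Banach lattice which does not contain~$c_0$.
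\end{abstract}
\maketitle

{\small
\noindent{\bf Keywords:} Heisenberg group, Banach lattices, cotype, bi-Lipschitz embeddings, distortion, groups of polynomial growth

\smallskip
\noindent{\bf 2020 Mathematics Subject Classification:} 46B85, 46B42, 20F65, 53C17
}
\tableofcontents

\section{Introduction}

Semmes \cite{Sem} observed that, by Pansu's differentiation theorem, a nonabelian Carnot group has no bi-Lipschitz embedding into a Euclidean space. The problem of deciding which Banach spaces contain such a group, or a nonabelian finitely generated nilpotent group, has been studied ever since (see, e.g., \cite[Section~10.3]{LeD}). The main nonembedding theorems concern two kinds of targets.

In spaces with the Radon--Nikod\'ym property, Lipschitz maps can be differentiated \cite{CK1}, \cite{Lee-Nao}. For uniformly convex targets this has quantitative forms, proved in \cite{ANT}, \cite{Li}, \cite{Laf-Nao}, and \cite{Ryo}. In $L^1$ there is no derivative. Cheeger and Kleiner \cite{CK2} proved that the Heisenberg group nevertheless does not embed into $L^1$, by a reduction to sets of finite perimeter. The first rate was obtained in \cite{CKN} and the sharp rates in \cite{NY1} and \cite{NY2}. The nonembedding theorem was extended to nilpotent groups in \cite{EGLNN}. Already the lattice $L^2(L^1)$ is covered by neither theory.

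In this paper we solve the problem for finitely generated groups of polynomial growth when the target is a Banach lattice $X$. If such a group is not virtually abelian, then it embeds into $X$ if and only if $X$ has no finite cotype (Theorem~\ref{thm:char}). The ``if'' part is due to Baudier and Lancien \cite{Bau-Lan}. We also obtain that no open subset of a nonabelian Carnot group embeds into a lattice of finite cotype.

For the discrete Heisenberg group $\He^{2d+1}_\Z$ the result is more precise. Let $p=4$ if $d=1$ and $p=2$ if $d\ge2$. If $X$ satisfies a lower $q$-estimate, in particular if it has cotype $q$, then every embedding into $X$ of the ball of radius $R$ has distortion at least
$$
c\,(\log R)^{1/q}\quad\text{if } q>p\,,\qquad\qquad
(\log R)^{1/p-o(1)}\quad\text{if } q\le p
$$
(Theorem~\ref{thm:sharp}). The first bound is attained in $\ell^q$, up to the constant. The second is attained in $L^1$, up to a power of $\log\log R$. For $X=L^1$ the results of \cite{NY1} and \cite{NY2} have no such factor. We do not know whether it can be removed for all lattices with $q\le p$.

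For the Carnot groups themselves we do not obtain a necessary and sufficient condition on $X$. We show, however, that finite cotype cannot be weakened to the absence of $c_0$ (Theorem~\ref{thm:KB}).

The proof of the lower bounds uses neither sets of finite perimeter nor the theorems on $L^1$ quoted above. We average the horizontal gradient of a map at increasing scales and take its Euclidean length in the sense of the lattice. The loss in Jensen's inequality between two scales is a nonnegative lattice-valued function, which we call the excess (Definition~\ref{def:excess}). An elementary scalar argument shows that the increments of the map in a commutator direction are small wherever the excess is small (Propositions~\ref{prop:heis} and~\ref{prop:nil}). The main difficulty is that this holds only after averaging, and averaging may reduce the norm of a lattice-valued function by a large factor. We overcome it by subtracting the increments from a quantity which is monotone with respect to the scale (Lemma~\ref{lm:key}).

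Several ingredients have known counterparts. The excess is a two-scale form of De Giorgi's excess. One-homogeneous subadditive functions are used in \cite[Section~9]{DDMM} to differentiate curves with values in $L^1$ in a weak sense. The scalar argument is a quantitative form of the analysis of sets with constant horizontal normal in \cite{FSSC} and \cite{AKL}. Long and thin configurations are also responsible for the exponent $4$ in \cite{NY2}. The selection of a good scale by means of a telescoping sum is a standard device, used for instance in \cite{CKN}.

\section{Banach lattices and averages on a nilpotent group}\label{sec:prel}

All Banach lattices are real. We refer to \cite{LT} and \cite{MN} for their general theory, and to \cite{LeD} for Carnot groups.

\begin{definition}\label{def:lower}
Let $1\le q<\infty$. A Banach lattice $X$ satisfies a {\em lower $q$-estimate\/} if there is a constant $C_X$ such that
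\begin{equation}\label{lower}
\Big(\sum_i\|x_i\|^q\Big)^{1/q}\le C_X\Big\|\sum_i x_i\Big\|
\end{equation}
for every finite family of pairwise disjoint elements $x_i\ge0$.
\end{definition}

\begin{remark}\label{rem:lower}
The following facts can be found in \cite[Section~1.f]{LT}. A lattice of cotype $q$ satisfies a lower $q$-estimate. A lattice has finite cotype if and only if it satisfies a lower $q$-estimate for some $q$. A lower $q$-estimate implies \eqref{lower} for all finite families of elements $x_i\ge 0$, disjoint or not. Since \eqref{lower} remains true when $q$ increases, we assume from now on that $q>1$.
\end{remark}

\begin{lemma}\label{lm:renorm}
If $X$ satisfies a lower $q$-estimate, then it has a $C_X$-equivalent lattice norm such that
\begin{equation}\label{monotone}
\|u-\theta v\|^q\le\|u\|^q-\theta\|v\|^q
\qquad\text{for } 0\le v\le u\,,\ 0\le\theta\le1\,.
\end{equation}
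\end{lemma}

\begin{proof}
Take as new norm of $x$ the supremum of $(\sum_i\|x_i\|^q)^{1/q}$ over all finite families $x_i\ge0$ with $\sum_i x_i\le|x|$. It lies between $\|x\|$ and $C_X\|x\|$, and it satisfies the triangle inequality by the Riesz decomposition property. Joining a family for $u-v$ and a family for $v$, we obtain \eqref{monotone} for $\theta=1$. The general case follows because the left-hand side is convex in $\theta$.
\end{proof}

Until the end of Section~\ref{sec:nil}, $X$ is a Banach lattice whose norm satisfies \eqref{monotone}.

Let $N$ be a Carnot group of step $s$ and homogeneous dimension $Q$. Its horizontal layer is identified with the Euclidean space $\R^m$, and $|y|$ denotes the Carnot--Carath\'eodory distance of $y$ from the identity. For $j\in\Z$ we set
$$
B_j:=\{y\in N:|y|\le4^j\}\,,
$$
and we normalize the Haar measure so that $B_j$ has measure $4^{jQ}$. The symbol $\lesssim$ denotes an inequality up to a constant depending only on $N$ and $q$. We have
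\begin{equation}\label{conj}
|aya^{-1}|\lesssim 4^j\,4^{(l-j)/s}
\qquad\text{for } a\in B_{j+1}\,,\ y\in B_l\,,\ l\le j\,.
\end{equation}
Indeed, by dilation we may take $j=0$. Conjugation is linear in exponential coordinates, and on bounded sets the Euclidean norm $|y|_e$ of these coordinates satisfies $|y|_e\lesssim|y|\lesssim|y|_e^{1/s}$.

Let $G$ be a simply connected nilpotent Lie group and let $\pi\colon N\to G$ be a homomorphism of Lie groups. For a function $u$ on $G$ and for $y\in N$ we define
$$
(R_yu)(x):=u(x\,\pi(y))\,,
$$
so that $R_yR_z=R_{yz}$.

\begin{definition}\label{def:adm}
A map $f\colon G\to X$ is {\em admissible\/} if it is smooth, has compact support, and takes values in a finite dimensional subspace of $X$. Its gradient $\nabla f\colon G\to X^m$ is defined by
$$
w\cdot\nabla f:=\frac{d}{d\theta}R_{\exp(\theta w)}f\,\Big|_{\theta=0}
\qquad\text{for every } w\in\R^m\,.
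$$
\end{definition}

\begin{remark}\label{rem:CK}
The range of an admissible map lies in the ideal generated by one element $x_*\ge0$. By Kakutani's theorem this ideal can be identified, as a vector lattice, with a space $C(\Omega)$, where $\Omega$ is compact and $\|\cdot\|\le\|x_*\|\,\|\cdot\|_\infty$. Let $\CC$ be the space of continuous functions from $G$ into $C(\Omega)$ with compact support, endowed with the norm
$$
\|u\|_q:=\Big(\int_G\|u(x)\|^q\,dx\Big)^{1/q}.
$$
This is a lattice norm which satisfies \eqref{monotone} and is preserved by every $R_y$.

We regard the elements of $\CC$ as real functions on $G{\times}\Omega$, so that inequalities between them can be checked for each $\omega\in\Omega$ separately. For $V\in\CC^m$ the pointwise Euclidean length $|V|$ belongs to $\CC$. We write $\|\nabla f\|_q$ for the norm of $|\nabla f|$.
\end{remark}

\begin{definition}\label{def:average}
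An {\em average\/} is an operator $T=\int_N R_y\,d\mu(y)$, where $\mu$ is a probability measure with compact support. We say that $T$ is {\em carried\/} by any set of full measure. The density of $\mu$, if it exists, is the {\em kernel\/} of $T$. The average corresponding to the uniform measure on $B_j$ is denoted by $A_j$. For $l\le k$ we set
$$
P_{k,l}:=A_kA_{k-1}\cdots A_{l+1}\,,
$$
where $P_{k,k}$ is the identity. Finally, $P_k$ is the average corresponding to the law of the convergent product $y_ky_{k-1}y_{k-2}\cdots$, where the $y_j$ are independent and uniformly distributed in $B_j$.
\end{definition}

\begin{remark}\label{rem:average}
Averages are positive contractions of $\CC$. Inequalities between averages are always understood on nonnegative functions. Since the Haar measure of $N$ is bi-invariant,
\begin{equation}\label{shift}
A_jT\le4^QA_{j+1}\qquad\text{if $T$ is carried by }\{|y|\le3\cdot4^j\}\,.
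\end{equation}
We have $P_k=P_{k,l}P_l$, and $P_l$ is carried by $B_{l+1}$. For $l<k$ both $P_k$ and $P_{k,l}$ have the form $A_kT$, with $T$ carried by $\{|y|\le4^k/3\}$. Therefore their kernels are equal to $4^{-kQ}$ on $B_{k-1}$, and
\begin{equation}\label{AP}
A_{k-1}\le4^QP_k\,,\qquad A_{k-1}\le4^QP_{k,l}\,.
\end{equation}
\end{remark}

From now on $f$ is a fixed admissible map. We set
\begin{equation}\label{defI}
I_j:=\sum_{t=0}^\infty4^{-t}P_{j-t}|\nabla f|\,.
\end{equation}
Then $I_j\in\CC$, $\|I_j\|_q\le2\|\nabla f\|_q$, and $I_j\le4I_{j+1}$. The next lemma collects some standard forms of the Poincar\'e inequality.

\begin{lemma}\label{lm:poincare}
The following properties hold.
\begin{itemize}
\item[(a)] If $|a|+|y|\le3\cdot4^j$, then $A_jR_a|R_yf-f|\lesssim|y|\,A_{j+1}|\nabla f|$.
\item[(b)] If $T$ is an average carried by $B_j$ with kernel bounded by $C4^{-jQ}$, then $|Tf-f|\lesssim C\,4^jI_{j+2}$.
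\item[(c)] If $g\in B_j$, then $|R_gf-f|\lesssim4^j(I_{j+3}+R_gI_{j+3})$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\gamma$ is a unit speed geodesic from the identity to $y$, then
$|R_yf-f|\le\int_0^{|y|}R_{\gamma(\theta)}|\nabla f|\,d\theta$, and (a) follows from \eqref{shift}.

By (a) and \eqref{AP},
$$
4^{-jQ}\!\int_{B_j}|R_yf-A_jf|\,dy
\le4^{-jQ}\!\int_{\{|z|\le2\cdot4^j\}}A_j|R_zf-f|\,dz
\lesssim4^jP_{j+2}|\nabla f|\,.
$$
In particular $|A_{j-1}f-A_jf|\lesssim4^jP_{j+2}|\nabla f|$. Since $A_if\to f$ as $i\to-\infty$, summation gives $|A_jf-f|\lesssim4^jI_{j+2}$. Together with the displayed inequality this proves (b).

To obtain (c) we write $|R_gf-f|\le R_g|f-A_jf|+|R_gA_jf-f|$ and apply (b) twice.
\end{proof}

\section{The notion of excess}

This section contains the only argument in which the geometry of $X$ is used. It turns an estimate for an average of a function into an estimate for its norm.

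\begin{definition}\label{def:excess}
For $l<k$ the {\em excess\/} of $f$ between the scales $l$ and $k$ is
$$
D_{k,l}:=P_{k,l}|P_l\nabla f|-|P_k\nabla f|\,.
$$
We also set
$$
S_k:=P_k|\nabla f|+|P_k\nabla f|\,,\qquad \sigma_k:=\|S_k\|_q^q\,.
$$
\end{definition}

\begin{remark}\label{rem:excess}
By Jensen's inequality $D_{k,l}\ge0$. Moreover,
\begin{equation}\label{PS}
P_{k,l}S_l=S_k+D_{k,l}\,.
\end{equation}
Hence $\sigma_k$ is nonincreasing in $k$, and $0\le\sigma_k\le2^q\|\nabla f\|_q^q$.
\end{remark}

\begin{lemma}\label{lm:key}
Let $l\le j<k$, $a\in B_{k-2}$, $\Lambda\ge1$, and $0\le\eta\le\Lambda$. Suppose that $v\in\CC$ satisfies
$$
0\le v\le R_aP_j|\nabla f|\,,\qquad
A_{k-2}v\le\Lambda D_{k,l}+\eta P_k|\nabla f|\,.
$$
Then
$$
\|v\|_q^q\le16^Q\Lambda\,(\sigma_l-\sigma_k)+q\,\eta\,\sigma_k\,.
$$
\end{lemma}

\begin{proof}
Let $c:=16^{-Q}$. The kernel of $cA_{k-2}R_a$ is at most $4^{-kQ}$ and vanishes outside $B_{k-1}$. By Remark~\ref{rem:average} there is an average $T$ such that
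$$
P_{k,j}=cA_{k-2}R_a+(1-c)T\,.
$$
Let $S:=P_{j,l}S_l$. Then $\|S\|_q^q\le\sigma_l$ and $S\ge P_j|\nabla f|$, so that $v\le R_aS$. We consider the function
$$
U:=cA_{k-2}\big(R_aS-\tfrac1\Lambda v\big)+(1-c)TS
=P_{k,l}S_l-\tfrac c\Lambda A_{k-2}v\,.
$$
The first expression, the convexity of $\|\cdot\|_q^q$, and \eqref{monotone} give
$$
\|U\|_q^q\le c\big(\|S\|_q^q-\tfrac1\Lambda\|v\|_q^q\big)+(1-c)\|S\|_q^q
\le\sigma_l-\tfrac c\Lambda\|v\|_q^q\,.
$$
The second expression, \eqref{PS}, and the hypothesis give
$$
U\ge S_k+(1-c)D_{k,l}-\tfrac{c\eta}\Lambda P_k|\nabla f|
\ge\big(1-\tfrac{c\eta}\Lambda\big)S_k\ge0\,.
$$
By Bernoulli's inequality $\|U\|_q^q\ge(1-qc\eta/\Lambda)\,\sigma_k$. The two bounds for $\|U\|_q^q$ yield the conclusion.
\end{proof}

We now sum over the scales.

\begin{proposition}\label{prop:sum}
Let $\Sc$ be a set of $M$ integers, let $h\ge1$ be an integer, let $\Lambda\ge1$, and let $0\le\eta\le\Lambda$. Suppose that for every $n\in\Sc$ the function $v_n\in\CC$ satisfies the following conditions:
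\begin{itemize}
\item[(a)] $0\le v_n\le\sum_{\alpha=1}^3R_{a_\alpha}I_{j_\alpha}$, where $a_\alpha\in B_{n+h-2}$ and $|j_\alpha-n|<h$, and both $a_\alpha$ and $j_\alpha$ may depend on $n$;
\item[(b)] $A_{n+h-2}v_n\le\Lambda D_{n+h,l}+\eta P_{n+h}|\nabla f|$ for every $l\le n-h$.
\end{itemize}
Then
$$
\sum_{n\in\Sc}\|v_n\|_q^q\lesssim(\Lambda h+\eta M)\,\|\nabla f\|_q^q\,.
$$
\end{proposition}

\begin{proof}
Let $v_{n,\alpha,t}:=\min\{4^tv_n,R_{a_\alpha}P_{j_\alpha-t}|\nabla f|\}$. By (a) and \eqref{defI} we have
$$
v_n\le\sum_{\alpha=1}^3\sum_{t=0}^\infty4^{-t}v_{n,\alpha,t}\,.
$$
We apply Lemma~\ref{lm:key} to $v_{n,\alpha,t}$, with $k=n+h$, $j=j_\alpha-t$, $l=n-h-t$, and with the constants $4^t\Lambda$ and $4^t\eta$. By Remark~\ref{rem:excess},
$$
\sum_{n\in\Sc}(\sigma_{n-h-t}-\sigma_{n+h})\le(2h+t)\,2^q\|\nabla f\|_q^q\,.
$$
Therefore
$$
\sum_{n\in\Sc}\|v_{n,\alpha,t}\|_q^q\lesssim4^t(2+t)(\Lambda h+\eta M)\,\|\nabla f\|_q^q\,.
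$$
Since $q>1$, the series $\sum_t4^{-t}4^{t/q}(2+t)^{1/q}$ converges, and we conclude by Minkowski's inequality.
\end{proof}

\section{Increments along horizontal segments}

Averages do not commute with $\nabla$, so $P_l\nabla f$ need not be a gradient. We show here that it can still be used to compute the increments of $f$ at scales much larger than $4^l$.

We fix a probability density $\kappa$ on $N$ which is supported in $B_0$ and is Lipschitz for the Carnot--Carath\'eodory distance. Let $\kappa_i$ be the probability density obtained by dilating $\kappa$ by the factor $4^i$, and let $K_i$ be the average with kernel $\kappa_i$.

\begin{lemma}\label{lm:segment}
Let $i\le j$, $l<j$, $y\in B_j$, and $w\in\R^m$ with $|w|\le4^j$. Then
\begin{multline*}
\Big|K_iR_y(R_{\exp w}f-f)-\int_0^1K_iR_{y\exp(\theta w)}(w\cdot P_l\nabla f)\,d\theta\Big|\\
\lesssim4^j\,4^{(Q+1)(j-i)}\,4^{(l-j)/s}A_{j+1}|\nabla f|\,.
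\end{multline*}
\end{lemma}

\begin{proof}
If $P_l$ is replaced by the identity, the left-hand side vanishes by the fundamental theorem of calculus. It is therefore enough to compare $K_iR_a$ with $K_iR_aR_z$ for $|a|\le2\cdot4^j$ and $z\in B_{l+1}$. Both averages are carried by $B_{j+1}$. Their kernels at a point $x$ are $\kappa_i(xa^{-1})$ and $\kappa_i(xz^{-1}a^{-1})$. By \eqref{conj} the distance between the two arguments is $|az^{-1}a^{-1}|\lesssim4^j4^{(l-j)/s}$. The Lipschitz constant of $\kappa_i$ is $\lesssim4^{-i(Q+1)}$. Hence
$$
|K_iR_aR_zu-K_iR_au|\lesssim4^{(Q+1)(j-i)}\,4^{(l-j)/s}A_{j+1}|u|
$$
for every $u\in\CC$. We take $u=w\cdot\nabla f$ and $a=y\exp(\theta w)$, and we integrate with respect to $z$ and $\theta$.
\end{proof}

The excess controls the direction of $P_l\nabla f$ in the following way.

\begin{lemma}\label{lm:direction}
Let $l<k$, $x_0\in G$, and $\omega\in\Omega$, and let all functions be evaluated at $\omega$. Let $V:=P_l\nabla f$. Then there is a unit vector $\nu\in\R^m$ such that the nonnegative function $E:=|V|-\nu\cdot V$ satisfies
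\begin{equation}\label{ED}
A_{k-1}E(x_0)\le4^QD_{k,l}(x_0)\,.
\end{equation}
Moreover, if $\tau$ is a unit vector orthogonal to $\nu$ and $0<\delta\le\lambda$, then on $G$ we have
\begin{eqnarray}
&\displaystyle
\lambda|\tau\cdot V|\le\delta|V|+\frac{\lambda^2}{2\delta}E\,,\label{twosided}\\
&\displaystyle
(\lambda\tau+\delta\nu)\cdot V\ge-\frac{2\lambda^2}{\delta}E\,.\label{onesided}
\end{eqnarray}
\end{lemma}

\begin{proof}
We choose $\nu$ such that $\nu\cdot P_k\nabla f(x_0)=|P_k\nabla f(x_0)|$. Then $P_{k,l}E(x_0)=D_{k,l}(x_0)$, and \eqref{ED} follows from \eqref{AP}. We have
$$
(\tau\cdot V)^2\le|V|^2-(\nu\cdot V)^2\le2E|V|\,,
$$
which gives \eqref{twosided} by the inequality between the geometric and arithmetic means. Inequality \eqref{onesided} follows from \eqref{twosided}, because $\delta\nu\cdot V=\delta|V|-\delta E$ and $\delta\le\lambda^2/\delta$.
\end{proof}

\begin{remark}
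The vector $\nu$ depends on $(x_0,\omega)$. It will be used only to check, at the point $(x_0,\omega)$, inequalities in which $\nu$ does not appear. No measurability of $\nu$ is needed.
\end{remark}

\section{The Heisenberg groups}\label{sec:heis}

In this section $N=G=\He^{2d+1}$ and $\pi$ is the identity. The horizontal layer is $\R^{2d}$, the centre is generated by a vector $Z$, and
\begin{equation}\label{law}
\exp w\,\exp w'=\exp(w+w')\exp\big(\tfrac12(Jw\cdot w')Z\big)
\end{equation}
for $w,w'\in\R^{2d}$, where $J$ is the standard complex structure. We recall that $p=4$ if $d=1$ and $p=2$ if $d\ge2$. We set
\begin{equation}\label{defun}
g_n:=\exp(4^{2n}Z)\,,\qquad u_n:=4^{-n}|R_{g_n}f-f|\,.
\end{equation}
The element $g_n$ is the commutator of two horizontal segments of length $4^n$, so it belongs to $B_{n+1}$.

\begin{proposition}\label{prop:heis}
There are an integer $C_0\ge5$ and a constant $C_1$, depending only on $d$, with the following property. For $n\in\Z$ and for an integer $b\ge0$ let
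$$
H_{n,b}:=C_1(I_{n-b+4}+R_{g_n}I_{n-b+4}+I_{n+b+4})\,,\qquad h:=C_0(b+1)\,.
$$
Then $u_n\le H_{n,0}$, and for every $l\le n-h$ we have
\begin{equation}\label{heis}
A_{n+h-2}\big(u_n-4^{-b}H_{n,b}\big)^+\lesssim4^{b(p-1)}D_{n+h,l}\,.
\end{equation}
\end{proposition}

\begin{proof}
The inequality $u_n\le H_{n,0}$ follows from Lemma~\ref{lm:poincare}(c). To prove \eqref{heis} we set $k:=n+h$, we fix $(x_0,\omega)$, and we take $\nu$, $V$, and $E$ from Lemma~\ref{lm:direction}. We write
$$
g:=g_n\,,\qquad r:=4^n\,,\qquad\delta:=4^{n-b}\,,\qquad K:=K_{n-b}\,.
$$
We also set $\lambda:=4^{n+b}$ if $d=1$ and $\lambda:=r$ if $d\ge2$. In both cases $\lambda^2/\delta=r\,4^{b(p-1)}$.

\step{Step 1. Two polygonal paths.}
If $d=1$, let $\tau$ be the unit vector with $J\tau=\nu$, and consider the vectors
$$
\lambda\tau+\delta\nu\,,\quad-\lambda\tau+\delta\nu\,.
$$
If $d\ge2$, let $\tau$ be a unit vector orthogonal to $\nu$ and $J\nu$, and consider the vectors
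$$
\lambda\tau+\delta\nu\,,\quad\lambda J\tau+\delta\nu\,,\quad
-\lambda\tau+\delta\nu\,,\quad-\lambda J\tau+\delta\nu\,.
$$
By \eqref{law} the product of their exponentials is $zg$, where $z:=\exp(2\delta\nu)$ in the first case and $z:=\exp(4\delta\nu)$ in the second. The product in the reverse order is $zg^{-1}$. We thus obtain a horizontal polygonal path from the identity to $zg$, and another one from $g$ to $z$.

Let $j:=n+b+2$. Each segment of these paths has the form $\theta\mapsto y\exp(\theta w)$, with $y\in B_j$ and $|w|\le4^j$. By \eqref{onesided} it satisfies
\begin{equation}\label{wV}
w\cdot V\ge-2r\,4^{b(p-1)}E\,.
\end{equation}

\step{Step 2. Integration along the paths.}
We apply Lemma~\ref{lm:segment} to each segment, with $i=n-b$. Since $l\le n-C_0(b+1)$, for $C_0$ large enough the error is
$\lesssim\delta A_{j+1}|\nabla f|\lesssim\delta I_{n+b+4}$.
We sum over the segments and use \eqref{wV}. As $g$ is central, we obtain
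\begin{equation}\label{paths}
\min\{R_gKR_zf-Kf,\ KR_zf-R_gKf\}\ge-Cr\,4^{b(p-1)}TE-C\delta I_{n+b+4}\,,
\end{equation}
where $C$ depends only on $d$ and $T$ is an average carried by $B_{j+1}$.

\step{Step 3. Conclusion.}
The averages $K$ and $KR_z$ are carried by $B_{n-b+2}$ and have kernels $\lesssim\delta^{-Q}$. By Lemma~\ref{lm:poincare}(b),
$$
|Kf-f|+|KR_zf-f|\lesssim\delta I_{n-b+4}\,.
$$
Hence the two functions in the minimum in \eqref{paths} differ from $R_gf-f$ and $f-R_gf$, respectively, by $\lesssim\delta(I_{n-b+4}+R_gI_{n-b+4})$. Dividing by $r$, for $C_1$ large enough we get
$$
(u_n-4^{-b}H_{n,b})^+\lesssim4^{b(p-1)}TE\qquad\text{on }G\,.
$$
Since $j+1\le k-2$, by \eqref{shift} and \eqref{ED} we have $A_{k-2}TE(x_0)\lesssim D_{k,l}(x_0)$. This proves \eqref{heis} at $(x_0,\omega)$.
\end{proof}

For $M\ge2$ we define
\begin{equation}\label{Phi}
\Phi(M):=\begin{cases}
M^{1/q}&\text{if } q>p\,,\\
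M^{1/p}(\log M)^{-1-1/p}&\text{if } q=p\,,\\
M^{1/p}(\log M)^{-1/p}&\text{if } q<p\,.
\end{cases}
\end{equation}
We can now compare vertical increments and horizontal derivatives in the norm of the lattice.

\begin{theorem}\label{thm:vertical}
Let $f\colon\He^{2d+1}\to X$ be admissible. For every set $\Sc$ of $M\ge2$ integers we have
\begin{equation}\label{minheis}
\min_{n\in\Sc}\|u_n\|_q\lesssim\frac{\|\nabla f\|_q}{\Phi(M)}\,.
\end{equation}
If $q>p$, we have the stronger inequality
\begin{equation}\label{strong}
\sum_{n\in\Z}\|u_n\|_q^q\lesssim\|\nabla f\|_q^q\,.
\end{equation}
\end{theorem}

\begin{proof}
We cut $u_n$ into layers. Let $u_{n,0}:=u_n$, and for $b\ge1$ let
$$
u_{n,b}:=\min\{u_{n,b-1},4^{-b}H_{n,b}\}\,,\qquad v_{n,b}:=u_{n,b-1}-u_{n,b}\,.
$$
Then $0\le u_{n,b}\le4^{-b}H_{n,b}$ for every $b\ge0$. Therefore
$$
0\le4^bv_{n,b}\le4H_{n,b-1}\,,\qquad v_{n,b}\le(u_n-4^{-b}H_{n,b})^+.
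$$
By Proposition~\ref{prop:heis} the functions $4^bv_{n,b}/(4C_1)$ satisfy the hypotheses of Proposition~\ref{prop:sum}, with $h=C_0(b+1)$, $\Lambda\lesssim4^{bp}$, and $\eta=0$. Hence
$$
\Big(\sum_{n\in\Sc}\|v_{n,b}\|_q^q\Big)^{1/q}\lesssim4^{b(p/q-1)}b^{1/q}\,\|\nabla f\|_q\,.
$$
For every integer $L\ge1$ we have $u_n\le4^{-L}H_{n,L}+\sum_{b=1}^Lv_{n,b}$. Since $\|H_{n,L}\|_q\lesssim\|\nabla f\|_q$, we obtain
\begin{equation}\label{layers}
\Big(\sum_{n\in\Sc}\|u_n\|_q^q\Big)^{1/q}
\lesssim\Big(4^{-L}M^{1/q}+\sum_{b=1}^L4^{b(p/q-1)}b^{1/q}\Big)\|\nabla f\|_q\,.
\end{equation}

If $q>p$, we let $L\to\infty$. This gives \eqref{strong}, and hence \eqref{minheis}.

If $q\le p$, let $L$ be the least positive integer with $4^{pL}\ge M/\log M$, so that $L\lesssim\log M$. For $q=p$ the sum over $b$ is $\lesssim(\log M)^{1+1/p}$. For $q<p$ it is $\lesssim4^{-L}(4^{pL}L)^{1/q}\lesssim4^{-L}M^{1/q}$. In both cases \eqref{minheis} follows by dividing \eqref{layers} by $M^{1/q}$.
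\end{proof}

\section{General nilpotent groups}\label{sec:nil}

In this section $G$ is any nonabelian simply connected nilpotent Lie group, with Lie algebra $\mathfrak g$ and step $s$. We obtain an estimate similar to \eqref{minheis}, with a smaller exponent.

Since $\mathfrak g$ is nilpotent and nonabelian, there are $\xi_1,\xi_2\in\mathfrak g$ such that
\begin{equation}\label{bracket}
[\xi_1,\xi_2]\notin[\mathfrak g,[\mathfrak g,\mathfrak g]]\,.
\end{equation}
Let $N$ be the free nilpotent group of step $s$ whose horizontal layer $\R^2$ has the orthonormal basis $e_1,e_2$. Let $\pi\colon N\to G$ be the homomorphism whose differential maps $e_i$ to $\xi_i$. We set $Z:=[e_1,e_2]$, and we define $g_n\in N$ and $u_n\in\CC$ by \eqref{defun}.

The subgroups $\exp(\R e_1)$ and $\exp(\R e_2)$ generate $N$. We can therefore fix a finite product
\begin{equation}\label{word}
\exp Z=\exp(t_1e_1)\exp(t_2e_2)\exp(t_3e_1)\cdots
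\end{equation}
and an integer $c\ge1$ with $\sum_i|t_i|\le4^c$. By dilation, $g_n\in B_{n+c}$.

\begin{proposition}\label{prop:nil}
There is an integer $C_0\ge c+4$, depending only on $N$, with the following property. If $n\in\Z$, $b\ge0$ is an integer, $h:=C_0(b+1)$, and $l\le n-h$, then
$$
A_{n+h-2}u_n\lesssim4^{3b}D_{n+h,l}+4^{-b}P_{n+h}|\nabla f|\,.
$$
\end{proposition}

\begin{proof}
We set $k:=n+h$, we fix $(x_0,\omega)$, and we take $\nu$, $V$, and $E$ from Lemma~\ref{lm:direction}. We write
$$
g:=g_n\,,\quad\lambda:=4^{n+b}\,,\quad\delta:=4^{n-b}\,,\quad i:=n-sb\,,\quad j:=n+b+c\,.
$$

\step{Step 1. Estimate of the smoothed increment.}
Let $\tau$ be the unit vector orthogonal to $\nu$ with $[\tau,\nu]=Z$. Since $N$ is free, the assignment $e_1\mapsto\lambda\tau$, $e_2\mapsto\delta\nu$ defines an automorphism of $N$. It maps $\exp Z$ to $g$. Applying it to \eqref{word}, we obtain a horizontal polygonal path from the identity to $g$, of length at most $4^j$. Each of its sides $w$ is a bounded multiple of $\lambda\tau$ or of $\delta\nu$. By \eqref{twosided},
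$$
|w\cdot V|\lesssim\delta|V|+4^{n+3b}E\le\delta P_l|\nabla f|+4^{n+3b}E\,.
$$
We apply Lemma~\ref{lm:segment} to each side. For $C_0$ large enough the error is $\lesssim\delta A_{j+1}|\nabla f|$. All averages which act on $E$ or $|\nabla f|$ in the resulting estimate are carried by $B_{j+2}\subset B_{k-2}$. By \eqref{shift} we obtain
\begin{equation}\label{nil1}
A_{k-2}|K_i(R_gf-f)|\lesssim4^{n+3b}A_{k-1}E+\delta A_{k-1}|\nabla f|\,.
\end{equation}

\step{Step 2. Removal of the smoothing.}
For $y\in B_i$ we have $|y|\le\delta$, and $|g^{-1}yg|\lesssim\delta$ by \eqref{conj}. Moreover,
$$
R_y(R_gf-f)-(R_gf-f)=R_g(R_{g^{-1}yg}f-f)-(R_yf-f)\,.
$$
For $C_0$ large enough, Lemma~\ref{lm:poincare}(a) applies to both terms on the right. Integrating against $\kappa_i(y)$, we get
\begin{equation}\label{nil2}
A_{k-2}|K_i(R_gf-f)-(R_gf-f)|\lesssim\delta A_{k-1}|\nabla f|\,.
\end{equation}
We add \eqref{nil1} and \eqref{nil2} and divide by $4^n$. The conclusion at $(x_0,\omega)$ follows from \eqref{AP} and \eqref{ED}.
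\end{proof}

\begin{theorem}\label{thm:nil}
Let $f\colon G\to X$ be admissible. For every set $\Sc$ of $M\ge2$ integers we have
$$
\min_{n\in\Sc}\|u_n\|_q\lesssim\Big(\frac{\log M}{M}\Big)^{1/(4q)}\|\nabla f\|_q\,.
$$
\end{theorem}

\begin{proof}
By Lemma~\ref{lm:poincare}(c) we have $u_n\lesssim I_{n+c+3}+R_{g_n}I_{n+c+3}$. Thanks to Proposition~\ref{prop:nil}, we can apply Proposition~\ref{prop:sum} to a constant multiple of $u_n$. This gives
$$
\sum_{n\in\Sc}\|u_n\|_q^q\lesssim\big(4^{3b}(b+1)+4^{-b}M\big)\|\nabla f\|_q^q
$$
for every integer $b\ge0$. It remains to take the least $b$ with $4^{4b}\ge M/\log M$.
\end{proof}

\section{The distortion of balls}

We now prove the nonembedding theorems. For a metric space $Y$ we denote by $c_X(Y)$ the infimum of $\operatorname{Lip}(\varphi)\operatorname{Lip}(\varphi^{-1})$ over all injective maps $\varphi\colon Y\to X$. The change of norm in Lemma~\ref{lm:renorm} alters $c_X(Y)$ by at most a factor $C_X$.

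Let $G$, $N$, $\pi$, and $g_n$ be as in Section~\ref{sec:heis} or as in Section~\ref{sec:nil}, and let $\rho$ be a left invariant Riemannian distance on $G$. Let $\Gamma\subset G$ be a {\em net\/} containing the identity. This means that the mutual distances of its points are bounded away from zero and that $\rho(x,\Gamma)$ is bounded on $G$. We set
$$
\Gamma_R:=\{\gamma\in\Gamma:\rho(1,\gamma)\le R\}\,.
$$
In this section constants may also depend on $G$, $\pi$, $\rho$, $\Gamma$, and $C_X$.

\begin{remark}\label{rem:geometry}
The volume $\operatorname{vol}(R)$ of a ball of radius $R$ in $G$ satisfies $\operatorname{vol}(2R)\lesssim\operatorname{vol}(R)$, see \cite{Gui}. Moreover,
\begin{equation}\label{sizeg}
4^n\lesssim\rho(1,\pi(g_n))\lesssim4^n\qquad\text{for } n\ge0\,.
\end{equation}
The upper bound holds because $\pi$ is Lipschitz. For the lower bound we project onto the two-step group with Lie algebra $\mathfrak g/[\mathfrak g,[\mathfrak g,\mathfrak g]]$. In this group a path of length $\ell$ starting at the identity ends at a point whose exponential coordinates are $\lesssim\ell+\ell^2$. By \eqref{bracket}, or directly in the Heisenberg case, the coordinates of the projection of $\pi(g_n)$ have size comparable to $4^{2n}$.
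\end{remark}

\begin{lemma}\label{lm:net}
Let $R$ be large enough and suppose that $c_X(\Gamma_R)<\Delta\le\sqrt R$. Then there are a nonzero admissible map $f$ and a set $\Sc\subset\Z$, with cardinality comparable to $\log R$, such that
$$
\|\nabla f\|_q\lesssim\Delta\,\|u_n\|_q\qquad\text{for every } n\in\Sc\,.
$$
\end{lemma}

\begin{proof}
Let $\varphi\colon\Gamma_R\to X$ satisfy $\varphi(1)=0$ and
$$
\rho(\gamma,\gamma')/\Delta\le\|\varphi(\gamma)-\varphi(\gamma')\|\le\rho(\gamma,\gamma')\,.
$$
We set $\tilde\varphi(\gamma):=\min\{1,2-2\rho(1,\gamma)/R\}\,\varphi(\gamma)$ on $\Gamma_R$, and $\tilde\varphi:=0$ on $\Gamma\setminus\Gamma_R$. This map is $3$-Lipschitz on $\Gamma$ and agrees with $\varphi$ on $\Gamma_{R/2}$.

Let $\psi\in C^\infty_c(G)$ be nonnegative and such that $\sum_{\gamma\in\Gamma}\psi(\gamma^{-1}x)\ge1$ on $G$. We define
\begin{equation}\label{extension}
f(x):=\frac{\sum_\gamma\psi(\gamma^{-1}x)\,\tilde\varphi(\gamma)}{\sum_\gamma\psi(\gamma^{-1}x)}\,.
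\end{equation}
Near each point only a bounded number of terms occur, and the corresponding values of $\tilde\varphi$ are at bounded mutual distances. Hence $f$ is admissible and the components of $\nabla f$ are bounded by a constant, so that
$$
\|\nabla f\|_q^q\lesssim\operatorname{vol}(2R)\lesssim\operatorname{vol}(R/8)\,.
$$
For the same reason $\|f(x)-\tilde\varphi(\gamma)\|\lesssim1$ if $\gamma$ is a point of $\Gamma$ nearest to $x$.

Let $\Sc$ be the set of integers $n$ with $C\sqrt R\le4^n\le R/C$, where $C$ is a large constant. Let $n\in\Sc$ and $\rho(1,x)\le R/8$. By \eqref{sizeg} the points of $\Gamma$ nearest to $x$ and to $x\,\pi(g_n)$ belong to $\Gamma_{R/2}$, and their distance is $\gtrsim4^n$. Since $4^n/\Delta\ge C$, we obtain
$$
\|f(x\,\pi(g_n))-f(x)\|\gtrsim4^n/\Delta\,.
$$
Therefore $\|u_n\|_q^q\gtrsim\Delta^{-q}\operatorname{vol}(R/8)$, and the lemma follows.
\end{proof}

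Finitely generated groups are endowed with a word metric. A discrete cocompact subgroup of $G$ is a net, and on it the word metric is bi-Lipschitz equivalent to $\rho$. This applies in particular to the integer Heisenberg group $\He^{2d+1}_\Z$.

\begin{theorem}\label{thm:sharp}
Let $X$ be a Banach lattice with a lower $q$-estimate, let $B(R)$ be the ball of radius $R\ge16$ in $\He^{2d+1}_\Z$, and let $\Phi$ be defined by \eqref{Phi}. Then
$$
c_X(B(R))\gtrsim\Phi(\log R)\,.
$$
\end{theorem}

\begin{proof}
We may assume that $R$ is large, and we may replace $B(R)$ by $\Gamma_R$, with $\Gamma=\He^{2d+1}_\Z$. If $2c_X(\Gamma_R)>\sqrt R$, there is nothing to prove. Otherwise we apply Lemma~\ref{lm:net} with $\Delta=2c_X(\Gamma_R)$, and we conclude by \eqref{minheis}.
\end{proof}

\begin{remark}\label{rem:sharp}
The exponents are optimal. The lattice $L^1$ satisfies a lower $q$-estimate for every $q$, and $c_{L^1}(B(R))$ is comparable to $(\log R)^{1/p}$ by \cite{NY1} and \cite{NY2}.

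For $q>p$ the known bound $c_{\ell^q}(B(R))\lesssim(\log R)^{1/q}$ matches Theorem~\ref{thm:sharp}. It follows from Assouad's construction \cite{Ass}, which we recall for later use. In a doubling space with distance $\rho$, choose for every $r\in2^\Z$ a maximal $r$-separated set. For each of its points $z$ consider the $1$-Lipschitz function
\begin{equation}\label{bump}
\varphi_{r,z}(x):=(2r-\rho(x,z))^+.
\end{equation}
For each $r$, only a bounded number of these functions are nonzero at a given point. If $3r\le\rho(x,y)<6r$ and $\rho(x,z)<r$, then $\varphi_{r,z}(x)-\varphi_{r,z}(y)\ge\rho(x,y)/6$. For $B(R)$ only $O(\log R)$ values of $r$ are needed, and the corresponding functions are the coordinates of the embedding.
\end{remark}

\begin{theorem}\label{thm:char}
Let $\Gamma$ be a finitely generated group of polynomial growth which is not virtually abelian, and let $X$ be a Banach lattice.
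\begin{itemize}
\item[(a)] If $X$ satisfies a lower $q$-estimate, with $q>1$, then the ball $B(R)$ of radius $R\ge16$ in $\Gamma$ satisfies
$$
c_X(B(R))\gtrsim\Big(\frac{\log R}{\log\log R}\Big)^{1/(4q)}.
$$
\item[(b)] $\Gamma$ admits a bi-Lipschitz embedding into $X$ if and only if $X$ has no finite cotype.
\item[(c)] If $X$ has finite cotype, then no nonempty open subset of a nonabelian Carnot group admits a bi-Lipschitz embedding into $X$.
\end{itemize}
\end{theorem}

\begin{proof}
Arguing as in Theorem~\ref{thm:sharp}, we deduce from Lemma~\ref{lm:net} and Theorem~\ref{thm:nil} that the bound in (a) holds for the balls of any net in any nonabelian simply connected nilpotent Lie group.

By Gromov's theorem \cite{Gro}, $\Gamma$ has a nilpotent subgroup of finite index, which can be taken torsion free. This subgroup is nonabelian, and its inclusion in $\Gamma$ is bi-Lipschitz. By Malcev's theorem (see \cite[Chapter~II]{Rag}) it is a discrete cocompact subgroup of a simply connected nilpotent Lie group. This proves (a).

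The ``only if'' part of (b) follows from (a) and Remark~\ref{rem:lower}. For the converse we use the theorem of \cite{Bau-Lan}: every metric space whose balls are finite admits a bi-Lipschitz embedding into every Banach space with no finite cotype.

On a net in a Carnot group, the Riemannian and Carnot--Carath\'eodory distances are bi-Lipschitz equivalent. Every ball of the net can be moved into a given open set by a dilation and a left translation. An embedding of the open set would therefore give embeddings of all these balls with bounded distortion. This contradicts the first paragraph and proves (c).
\end{proof}

We do not claim that the exponent in (a) is optimal.

\section{An embedding result}

A Banach lattice of finite cotype does not contain $c_0$. We conclude by showing that this weaker property is not enough in Theorem~\ref{thm:char}(c).

We shall use the following classical fact (see \cite[Section~1.c]{LT} and \cite[Sections~2.4 and~2.5]{MN}). A Banach lattice has a subspace isomorphic to $c_0$ if and only if it has a sublattice which is lattice isomorphic to $c_0$, and this happens if and only if it is not weakly sequentially complete.

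\begin{theorem}\label{thm:KB}
Every Carnot group $G$ admits a bi-Lipschitz embedding into a Banach lattice which has no subspace isomorphic to $c_0$.
\end{theorem}

\begin{proof}
In this proof $\rho$ is the Carnot--Carath\'eodory distance, which is geodesic and doubling.

\step{Step 1. Definition of the lattice.}
Let $(\varphi_i)_{i\in\mathcal I}$ be the family of the functions \eqref{bump} with $r=2^{-k}$ and $k\ge1$. We call $k$ the generation of $i$. Let $C_i$ be the closed ball of radius $2r$ which supports $\varphi_i$, and let $U_i$ be the concentric open ball of radius $4r$.

We endow $\Theta:=\mathcal I{\times}(0,1)$ with the product of the counting measure and the Lebesgue measure. For $x\in G$ let $F(x)$ be the characteristic function of $\{(i,t)\in\Theta:t<\varphi_i(x)\}$. For a measurable function $w\ge0$ on $\Theta$, with components $w_i:=w(i,\cdot)$, we set
$$
\rho_w(x,y):=\int_\Theta w\,|F(x)-F(y)|\,.
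$$
Let $\W$ be the set of those $w$ which have finitely many nonzero components and satisfy
$$
\sum_i\|w_i\|_\infty^2\le1\,,\qquad\rho_w\le\rho\,.
$$
Let $X$ be the space of measurable functions $u$ on $\Theta$ such that
$$
\|u\|:=\sup_{w\in\W}\int_\Theta w|u|<+\infty\,.
$$
The characteristic function of $\{i\}{\times}(0,1)$ belongs to $\W$, so $\|u\|$ dominates the $L^1$ norm of each component of $u$. By Fatou's lemma $X$ is a Banach lattice. The map $x\mapsto F(x)-F(1)$ is $1$-Lipschitz from $G$ into $X$. By Remark~\ref{rem:sharp},
\begin{equation}\label{small}
\|F(x)-F(y)\|\ge\rho(x,y)/6\qquad\text{if }\rho(x,y)<3\,.
\end{equation}

\step{Step 2. Choice of test functions.}
Suppose that $X$ contains $c_0$. Then there are $u^n\ge0$ in $X$ and a constant $C_*$ such that $\|u^n\|>3$ and $\|u^1+\dots+u^n\|\le C_*$ for every $n$. In particular, each fixed component of $u^n$ tends to $0$ in $L^1(0,1)$.

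We fix an integer $M$ and construct inductively $n_1<\dots<n_M$ and $w^1,\dots,w^M\in\W$. When $w^l$ is chosen, we call an index $i$ of generation $k$ {\em large\/} for $w^l$ if $\|w^l_i\|_\infty\ge1/(Mk^2)$. There are at most $M^2k^4$ large indices in generation $k$. This classification is kept when $w^l$ is later decreased.

Suppose that $w^1,\dots,w^{l-1}$ have been chosen. Let $\mathcal J$ be the finite set of the indices of their nonzero components, and let $Y:=\bigcup_{j\in\mathcal J}C_j$. Given an integer $k_0$, let $\mathcal J'$ be the union of $\mathcal J$ and of the set of indices $i$ of generation at most $k_0$ with $U_i\cap Y\ne\emptyset$. Since $\mathcal J'$ is finite, we can choose $n_l>n_{l-1}$ such that the integral of $u^{n_l}$ on $\mathcal J'{\times}(0,1)$ is less than $1$. Hence there is $w^l\in\W$ which vanishes on $\mathcal J'{\times}(0,1)$ and satisfies
$$
\int_\Theta w^lu^{n_l}>2\,.
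$$

We now modify the earlier functions. For every $j\in\mathcal J$ we set their $j$-th components equal to zero on the intervals $\varphi_j(U_i)$, where $i$ runs over the large indices of $w^l$. If $U_i\cap Y=\emptyset$, this interval is $\{0\}$. Otherwise the generation of $i$ exceeds $k_0$. The total length of the intervals is therefore at most $\sum_{k>k_0}M^2k^42^{3-k}$. By the absolute continuity of the integral, $k_0$ can be fixed in advance so that each of the earlier integrals $\int_\Theta w^{l'}u^{n_{l'}}$ decreases by at most $1/M$. The modified functions still belong to $\W$.

At the end of the construction the functions $w^1,\dots,w^M$ involve pairwise disjoint sets of indices, and
\begin{equation}\label{test}
\int_\Theta w^lu^{n_l}>1\qquad\text{for } l=1,\dots,M\,.
\end{equation}
Moreover, if $l'<l$ and $i$ is large for $w^l$, then $\rho_{w^{l'}}$ vanishes on $U_i{\times}U_i$.

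\step{Step 3. The lattice does not contain $c_0$.}
We write $w^l=a^l+b^l$, where $a^l$ consists of the components with large indices. In each generation only a bounded number of the functions $\varphi_i$ are nonzero at a given point. Hence
$$
\rho_{b^l}\lesssim\sum_{k\ge1}\frac{\rho}{Mk^2}\lesssim\frac\rho M\,,
$$
with constants depending only on $G$.

We claim that $\sum_l\rho_{a^l}\le\rho$. Given $x\in G$, let $l$ be the largest integer such that $x\in C_i$ for some index $i$ which is large for $w^l$. On a small neighbourhood of $x$ the pseudodistances $\rho_{a^{l'}}$ vanish for $l'>l$, by the choice of $l$, and for $l'<l$, by Step~2. If there is no such $l$, they all vanish near $x$. Thus the claim holds locally. It then holds globally, because $\rho$ is geodesic.

It follows that $w:=w^1+\dots+w^M$ satisfies $\sum_i\|w_i\|_\infty^2\le M$ and $\rho_w\le C\rho$, with $C$ independent of $M$. For $M\ge C^2$ we therefore have $w/\sqrt M\in\W$, and \eqref{test} gives
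$$
C_*\ge\|u^{n_1}+\dots+u^{n_M}\|\ge\sqrt M\,.
$$
This is false for large $M$, so $X$ does not contain $c_0$.

\step{Step 4. Large distances.}
Let $X_0$ be the $\ell^2$-sum of the spaces $\ell^\infty_n$, $n\ge1$. It is a reflexive lattice with no finite cotype. By \cite{Bau-Lan} a net in $G$ admits a bi-Lipschitz embedding into $X_0$. Formula \eqref{extension} turns it into a Lipschitz map $F_0\colon G\to X_0$ such that $\|F_0(x)-F_0(y)\|\gtrsim\rho(x,y)$ whenever $\rho(x,y)$ is large enough. After composing with a dilation, we may assume that this holds for $\rho(x,y)\ge3$.

By \eqref{small} the map $x\mapsto(F(x)-F(1),F_0(x))$ is a bi-Lipschitz embedding of $G$ into $X\oplus X_0$. This lattice is weakly sequentially complete, since both summands are, and therefore it does not contain $c_0$.
\end{proof}

\end{document}
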